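\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pE}{p_{\mathbb E}}
\newcommand{\sub}{\subseteq}

\begin{document}

\title[Cliques, cycles, trees, and all other graphs]{Subgraph counts and the ``second'' Kahn--Kalai Conjecture: cliques, cycles, trees, and all other graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Dubroff, Kahn and Park conjectured a bound on subgraph counts that strengthens the ``second'' Kahn--Kalai Conjecture, and proved it for cliques, cycles and trees of bounded degree. We give one short, elementary proof for all three cases. It makes no use of the structure of the graph being counted, so it proves their conjecture in full.
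\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Write $N(G,J)$ for the number of \emph{copies} of a graph $J$ in a graph $G$, that is, the number of subgraphs of $G$ isomorphic to $J$. The expected number of copies of $J$ in the random graph $G_{n,p}$ is then
\[
\EE_pX_J=N(K_n,J)\,p^{e_J},
\]
and we let this formula define $\EE_pX_J$ when $p>1$. Given $q\in(0,1]$, a graph $H$ is \emph{$q$-sparse} if each of its subgraphs $I$ has $\EE_qX_I\ge1$.

Our subject is a conjecture of Dubroff, Kahn and Park. Throughout, $F$ is a graph with at least one edge and at most $n$ vertices. (For other $F$ the inequalities below hold trivially, but need not be strict.)

\begin{conj}[{\cite[Conj.~1.7]{DKP1}}]\label{conj.main}
For some absolute constant $K$, every $q$-sparse $H$ satisfies
\[
N(H,F)<\EE_{Kq}X_F\quad\text{for all }F.
\]
\end{conj}

The motivation comes from thresholds. Let $p_c(H)$ be the $p$ at which $G_{n,p}$ contains a copy of $H$ with probability $1/2$. Two lower bounds on $p_c(H)$ are
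\begin{align*}
\pE(H)&=\min\{p:\EE_pX_I\ge 1/2\ \ \forall I\sub H\},\\
\pE^*(H)&=\min\{p:\EE_pX_I\ge N(H,I)/2\ \ \forall I\sub H\}.
\end{align*}
The ``second'' Kahn--Kalai Conjecture \cite[Conj.~2.1]{KK} asserts that $p_c(H)=O(\pE(H)\log v_H)$. The same bound with $\pE^*$ in place of $\pE$ follows from the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP} (see \cite{MNSZ,DKP1}), and Conjecture~\ref{conj.main} amounts to $\pE^*(H)=O(\pE(H))$.

Conjecture~\ref{conj.main} was proved with $K=O(\log^2n)$ in \cite{DKP1}, and with $K=O(\log(2e_H))$ by Tran \cite{Tran}, who also obtained a constant $K$ for certain hosts $H$, among them trees and regular graphs. OpenAI has since proved the second Kahn--Kalai Conjecture \cite{OAI1}, and also Talagrand's conjecture that the integral and fractional expectation thresholds have the same order \cite{OAI2}. Neither statement gives Conjecture~\ref{conj.main}: the first loses a logarithm, and the second compares $\pE^*(H)$ with a parameter that lies above $\pE(H)$. For general $H$ and constant $K$, the cases known to us are those of the following theorem (and disjoint unions of them).

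\begin{thm}[{Dubroff, Kahn and Park \cite[Theorems~1.4 and~1.5]{DKP2}}]\label{thm.DKP}
There are constants $L$ and $L(\Delta)$, $\Delta\ge1$, such that for every $q$-sparse $H$:
\begin{enumerate}
\item[\rm(a)] $N(H,F)<\EE_{Lq}X_F$ for all cliques and cycles $F$;
\item[\rm(b)] $N(H,F)<\EE_{L(\Delta)q}X_F$ for all trees $F$ of maximum degree $\Delta$.
\end{enumerate}
\end{thm}

The proof in \cite{DKP2}, the only one we know of, has separate arguments for cliques, trees and cycles, each split further according to the size of $q$. Our purpose is to give a simpler proof. It has no cases, uses nothing beyond the inequalities of Cauchy--Schwarz, Markov and Jensen, and applies to every $F$.

\begin{thm}\label{thm.main}
If $H$ is $q$-sparse and $p=2^{19}q$, then
\[
N(H,F)<\EE_pX_F\quad\text{for all }F.
\]
\end{thm}

\noindent\emph{Remarks.}
(a) Thus Theorem~\ref{thm.DKP} holds with $L=L(\Delta)=2^{19}$. In particular the degree restriction on trees can be dropped, as was asked in \cite{DKP2}.

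\smallskip\noindent
(b) Theorem~\ref{thm.main} is Conjecture~\ref{conj.main}. Since any $H\sub K_n$ with an edge is $q$-sparse for $q=\min\{1,2\pE(H)\}$, it gives $\pE^*(H)\le2^{20}\pE(H)$, and so, with \cite{FKNP}, another proof of the second Kahn--Kalai Conjecture.

\medskip\noindent
\textbf{Outline and preview.}
We give the edges of $K_n$ independent random \emph{levels} $0,1,2,\ldots$, with level $i$ having probability about $256^{i+1}q$. The main point, proved in Section~\ref{sec.embed}, is that $K_n$ then probably contains a copy of $H$ whose levels are small on average. Such a copy supplies $N(H,F)$ copies of $F$ whose levels are also small on average, and in Section~\ref{sec.count} a first moment calculation shows that there cannot be many of these. Sparseness is used only in Section~\ref{sec.prelim}, to show that a symmetric event is nearly uncorrelated with any product of mean zero functions of the levels of edges of $H$.

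The frame of this argument is borrowed. Geometric levels, and their use in a first moment calculation like that of Section~\ref{sec.count}, come from the proof of Talagrand's conjecture in \cite{OAI2}, which builds on work of Pham \cite{Pham}. A condition on initial segments like our \eqref{eq.low}, and the summation by parts that exploits it, appear in Fischer and Person's version of that proof \cite[Lemmas~3.6 and~4.3]{FP}. In those papers the set with small levels is found by a minimum fragment argument, and one needs to know that \emph{no} cheap cover exists. Sparseness only excludes covers consisting of all copies of a subgraph of $H$. What is new here is Lemma~\ref{lem.embed}, which makes do with this weaker hypothesis, and its proof by orthogonality. The idea of trying orthogonality came from its recent use on Talagrand's convexity problems \cite{Li,PT,OAI3}. No result of any of these papers is needed below.

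\subsection*{Usage}
The numbers of vertices and edges of a graph $J$ are $v_J$ and $e_J$. We write $[k]$ for $\{1,\ldots,k\}$ and $[0,k]$ for $\{0,\ldots,k\}$. The group $S_n$ of permutations of $V(K_n)$ acts on edges and subgraphs in the obvious way.

From now on $q$ and the $q$-sparse graph $H$ are fixed. Since $\EE_qX_H\ge1$ forces $v_H\le n$, we may regard $H$ as a subgraph of $K_n$.

\section{Preliminaries}\label{sec.prelim}

For $i\ge0$ put
\[
t_i=\min\{1,\,256^{i+1}q\},
\]
and let $r$ be the least index with $t_r=1$. Let $\xi$ be a random element of $[0,r]$ with
\[
\pr(\xi\le i)=t_i\qquad(i\in[0,r]).
\]
The \emph{levels} $\ell(x)$, $x\in E(K_n)$, are independent copies of $\xi$. A function $f=f(\ell)$ of the levels is \emph{symmetric} if $f(\ell\circ\pi)=f(\ell)$ for all $\pi\in S_n$. For $g:[0,r]\to\RR$, set
\[
w(g)=|\EE g(\xi)|+\sqrt{q\Var g(\xi)}.
\]

\begin{prop}\label{prop.orth}
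Let $f$ be symmetric with $|f|\le1$. Then for any distinct edges $x_1,\ldots,x_k$ of $H$ and any $g_1,\ldots,g_k:[0,r]\to\RR$,
\[
\Big|\EE\Big[f\prod_{j=1}^kg_j(\ell(x_j))\Big]\Big|\le\prod_{j=1}^kw(g_j).
\]
\end{prop}

\begin{proof}
Write $g_j=\EE g_j(\xi)+\bar g_j$. Expanding the products on both sides, we see that it suffices to prove, for each $A\sub[k]$,
\begin{equation}\label{eq.centered}
|c|\le q^{|A|/2}\sigma,\qquad\text{where }\ c=\EE\Big[f\prod_{j\in A}\bar g_j(\ell(x_j))\Big],\quad \sigma=\prod_{j\in A}\sqrt{\Var g_j(\xi)}.
\end{equation}
For $A=\emptyset$ this says $|\EE f|\le1$. Otherwise let $I\sub H$ consist of the edges $x_j$, $j\in A$, and their ends. Since $H$ is $q$-sparse,
\[
M:=N(K_n,I)\ge q^{-|A|}.
\]
Choose $\pi_1,\ldots,\pi_M\in S_n$ taking $I$ to its $M$ copies, and put
\[
Y_s=\prod_{j\in A}\bar g_j(\ell(\pi_sx_j))\qquad(s\in[M]).
\]
Each $Y_s$ has $\EE Y_s^2=\sigma^2$. It also has $\EE fY_s=c$, because $f$ is symmetric and $\ell\circ\pi_s$ has the same law as $\ell$. If $s\ne s'$, then some edge lies in $\pi_sI$ but not in $\pi_{s'}I$. This edge contributes to $Y_sY_{s'}$ a mean zero factor that is independent of all the others, so $\EE Y_sY_{s'}=0$. By Cauchy--Schwarz,
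\[
M|c|=\Big|\EE\Big[f\sum_sY_s\Big]\Big|\le\Big(\EE\Big[\Big(\sum_sY_s\Big)^2\Big]\Big)^{1/2}=\sqrt M\,\sigma,
\]
and \eqref{eq.centered} follows.
\end{proof}

The functions to which we will apply this are the following pieces of the constant function $1$.

\begin{prop}\label{prop.psi}
There are $\psi_0,\ldots,\psi_r:[0,r]\to\RR$ such that
\begin{enumerate}
\item[\rm(a)] $\psi_0+\cdots+\psi_r=1$;
\item[\rm(b)] $\psi_i(b)=0$ whenever $b>i$;
\item[\rm(c)] $\sum_{i=0}^r8^{i-1}w(\psi_i)<1/3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\varphi_i=t_i^{-1}\mathbf 1_{[0,i]}$, and take $\psi_0=\varphi_0$ and $\psi_i=\varphi_i-\varphi_{i-1}$ for $i\in[r]$. Then (b) is clear, and (a) holds because $\varphi_r=1$.

The variable $\psi_0(\xi)$ has mean $1$ and variance $1/t_0-1\le1/(256q)$, so $w(\psi_0)\le17/16$. For $i\in[r]$, the variable $\psi_i(\xi)$ has mean $0$ and variance
\[
\frac1{t_i}-\frac2{t_i}+\frac1{t_{i-1}}<\frac1{t_{i-1}}=\frac1{256^iq},
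\]
so $w(\psi_i)\le16^{-i}$. Hence the sum in (c) is at most $\frac18\big(\frac{17}{16}+\sum_{i\ge1}2^{-i}\big)=\frac{33}{128}<\frac13$.
\end{proof}

\section{Embedding}\label{sec.embed}

In this section we find the copy of $H$ with small levels.

\begin{lem}\label{lem.embed}
Let $x_1,\ldots,x_h$ be any ordering of $E(H)$. With probability greater than $1/2$, there is a $\pi\in S_n$ such that
\begin{equation}\label{eq.low}
\ell(\pi x_1)+\cdots+\ell(\pi x_k)<k\qquad\forall k\in[h].
\end{equation}
\end{lem}

\begin{proof}
Let $f$ be the indicator of the event that there is no such $\pi$. Then $f$ is symmetric, and we must show $\EE f<1/2$.

For a word $u=(i_1,\ldots,i_k)\in[0,r]^k$ with $k\le h$, put
\[
\Psi_u=\prod_{j=1}^k\psi_{i_j}(\ell(x_j)),
\]
and call $u$ \emph{heavy} if $i_1+\cdots+i_k\ge k\ge1$. Let $\mathcal G$ be the set of words of length $h$ with no heavy prefix (a word counts as a prefix of itself), and let $\mathcal B$ be the set of heavy words with no shorter heavy prefix. Then
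\begin{equation}\label{eq.split}
1=\sum_{u\in[0,r]^h}\Psi_u=\sum_{u\in\mathcal G}\Psi_u+\sum_{u\in\mathcal B}\Psi_u.
\end{equation}
Both equalities come from Proposition~\ref{prop.psi}(a). For the second, note that each word of length $h$ outside $\mathcal G$ extends exactly one $u\in\mathcal B$, and that the sum of $\Psi_{u'}$ over all extensions $u'\in[0,r]^h$ of $u$ is $\Psi_u$.

Suppose $u=(i_1,\ldots,i_h)\in\mathcal G$. If $\Psi_u\ne0$, then $\ell(x_j)\le i_j$ for all $j$ by Proposition~\ref{prop.psi}(b), so the identity permutation satisfies \eqref{eq.low} and $f=0$. Thus $f\Psi_u$ vanishes identically.

Now multiply \eqref{eq.split} by $f$ and take expectations. Proposition~\ref{prop.orth} gives
\[
\EE f=\sum_{u\in\mathcal B}\EE f\Psi_u\le\sum_{k=1}^h\ \sum_{i_1+\cdots+i_k\ge k}\ \prod_{j=1}^kw(\psi_{i_j}).
\]
Each word in the inner sum has $\prod_j8^{i_j-1}\ge1$. Inserting this factor and then summing over all of $[0,r]^k$, we get from Proposition~\ref{prop.psi}(c) that
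\[
\EE f\le\sum_{k=1}^h\Big(\sum_{i=0}^r8^{i-1}w(\psi_i)\Big)^k<\sum_{k\ge1}3^{-k}=\frac12.\qedhere
\]
\end{proof}

\section{Counting}\label{sec.count}

We can now prove Theorem~\ref{thm.main}, and with it Theorem~\ref{thm.DKP}. Put $m=e_F\ge1$, let $\mathcal F$ be the set of copies of $F$ in $H$, and let $N=|\mathcal F|=N(H,F)$. Since $\EE_pX_F>0$, we may assume $N\ge1$.

For $J\sub K_n$ write $\ell(J)=\sum_{x\in E(J)}\ell(x)$, and set
\[
Z=\sum_J512^{-\ell(J)},
\]
where $J$ runs over all copies of $F$ in $K_n$. We have
\[
\EE\,512^{-\xi}\le\sum_{i=0}^rt_i\,512^{-i}\le256q\sum_{i\ge0}2^{-i}=512q,
\]
so, by independence,
\begin{equation}\label{eq.EZ}
\EE Z\le N(K_n,F)(512q)^m.
\end{equation}

Order the edges of $H$ as $x_1,\ldots,x_h$ so that $\lambda_1\ge\cdots\ge\lambda_h$, where $\lambda_j$ is the number of members of $\mathcal F$ containing $x_j$, and put $\lambda_{h+1}=0$. By Markov's Inequality, $Z<2\EE Z$ with probability at least $1/2$. So by Lemma~\ref{lem.embed} we may fix levels $\ell$ and a permutation $\pi$ for which both $Z<2\EE Z$ and \eqref{eq.low} hold. Summing by parts,
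\begin{align*}
\sum_{J\in\mathcal F}\ell(\pi J)=\sum_{j=1}^h\lambda_j\,\ell(\pi x_j)
&=\sum_{k=1}^h(\lambda_k-\lambda_{k+1})\sum_{j=1}^k\ell(\pi x_j)\\
&\le\sum_{k=1}^h(\lambda_k-\lambda_{k+1})\,k=\sum_{j=1}^h\lambda_j=mN.
\end{align*}
Thus $\ell(\pi J)$ has average at most $m$ over $J\in\mathcal F$. The graphs $\pi J$ are $N$ distinct copies of $F$ in $K_n$, so Jensen's Inequality gives
\[
Z\ge\sum_{J\in\mathcal F}512^{-\ell(\pi J)}\ge N\cdot512^{-m}.
\]
Combining this with $Z<2\EE Z$ and \eqref{eq.EZ}, we conclude that
\[
N(H,F)\le512^mZ<2N(K_n,F)(2^{18}q)^m\le N(K_n,F)(2^{19}q)^m=\EE_pX_F.
\]
This proves Theorem~\ref{thm.main}.\qed

\end{document}
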